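\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\chib}{\underline{\chi}}
\newcommand{\etab}{\underline{\eta}}
\newcommand{\omb}{\underline{\omega}}
\newcommand{\bx}{\mathbf{x}}

\title{\bf Sharp inextendibility of the mass inflation singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
At the null singularity inside a black hole the metric stays continuous, while its connection, in double null coordinates, is not square integrable. This leaves open whether some other differentiable structure allows a better continuation.

We show, with no symmetry assumed of either the spacetime or its extension, that a continuous extension with connection in $L^p$, $1<p\le2$, forces the shear and expansion to lie in $L^p$ along a positive measure set of curves ending on the singularity. It follows that Luk's vacuum weak null singularities have no future extension with continuous metric and square integrable connection, which answers a question of Luk.

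For the plane wave model of the interior, with both polarizations and data of any size, we find the exact regularity of the best extension. A square integrable connection is possible if and only if the mass function stays bounded. For a Price tail with shear of order $v^{-q/2}$ the connection can lie in $L\log^bL$ if and only if $b<q/2-1$, and never in $L^p$ with $p>1$.
\end{abstract}

\section{Introduction}

According to strong cosmic censorship, generic initial data determine a spacetime that cannot be continued. The Kerr solution continues smoothly through its inner horizon, and Penrose proposed that the blueshift of infalling radiation destroys this behaviour \cite{penrose}. The outcome is mass inflation \cite{pi,ori92}: the horizon becomes a null singularity at which the mass function diverges but the metric remains continuous. Whether spacetime ends there depends on the regularity required of a continuation. Christodoulou's formulation \cite{chr} requires a continuous metric with locally square integrable connection, which is enough to make sense of Einstein's equations weakly.

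Droz \cite{droz} tested this picture in a colliding plane wave model of the region near the horizon (see also \cite{bdm}). For the power law and Gaussian data that he evolved numerically, the mass diverged along a null boundary and no spacelike singularity intervened. Null singularities were studied analytically by Ori and Flanagan \cite{of} and, in plane symmetry, by Ori \cite{ori98}. There are now theorems in spherical symmetry \cite{daf,lo} and without symmetry. Luk constructed stable vacuum null singularities of the expected strength \cite{luk}, and Dafermos and Luk proved that the Kerr Cauchy horizon persists with a continuous metric \cite{dl}. Sbierski gave criteria that exclude Lipschitz extensions \cite{sb-hol,sb-lip}, and Gurriaran \cite{gur} and Luk and Sbierski \cite{ls} proved Lipschitz inextendibility inside perturbed Kerr black holes.

Less is known at Christodoulou's regularity. Luk showed that the connection of his spacetimes is not square integrable in his coordinates, and posed the problem of excluding all other extensions \cite[Remark 6]{luk}. Sbierski posed the problem for $L^p$ \cite{sb-lip}, and the same gap is noted in \cite{ssw}. The difficulty is that continuous extensions need not share a $C^1$ structure \cite{cs1}. Two recent results come closest. Cameron and Sbierski \cite{cs2} exclude $L^p$ connections for every $p>1$, provided that both the spacetime and the extension are spherically symmetric. A preprint of OpenAI \cite{oai} treats arbitrary extensions with $p=2$ and shows that the extendible data near Kerr form a meagre set. That is a Baire category argument based on adding wave packets, and it does not decide whether a given singularity, such as one produced by a Price tail, is extendible.

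This paper gives a criterion that applies to a given spacetime and to arbitrary extensions, and that reaches down to $L^1$. Section 2 establishes the behaviour observed by Droz for all data of finite total shear. Section 3 proves the criterion, Theorem \ref{main}. Section 4 deduces the optimal regularity of the plane wave singularity (Theorem \ref{plane}) and solves Luk's problem (Theorem \ref{lukthm}).

Several ingredients have precedents. Sbierski detected the singularity by transport along the two-surfaces \cite{sb-hol} and bounded the velocity of infalling geodesics \cite{sb-lip}. Positive measure families of observers, and conservation of their volume, are used in \cite{oai}. Our causal lemma uses continuity arguments of the kind in \cite{sb-schw} and a deformation like the push-up of \cite{cg}. The new step is Lemma \ref{shear}, which bounds the shear pointwise although the extension is controlled only on a fixed fraction of each small ball.

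\section{The plane wave model}

We write double null metrics as
\begin{equation}\label{metric}
ds^2=-2e^\lambda du\,dv+g_{ab}(d\theta^a+s^adv)(d\theta^b+s^bdv),\qquad a,b=1,2,
\end{equation}
with $u$ and $v$ increasing to the future. Here $g^{ab}$ is the inverse of the two-metric. The letter $C$ denotes constants that may change from line to line, and $X\asymp Y$ means $C^{-1}Y\le X\le CY$.

In the model of \cite{droz}, $s^a=0$ and all functions depend only on $(u,v)$. Put
\[
g_{ab}=\rho\begin{pmatrix}e^{2\beta}\cosh\gamma&\sinh\gamma\\ \sinh\gamma&e^{-2\beta}\cosh\gamma\end{pmatrix},
\qquad m=\frac{\rho_{,u}\rho_{,v}\,e^{-\lambda}}{4\sqrt\rho}.
\]
The function $m$ is the mass function. Regard $\varphi=(\beta,\gamma)$ as a map into the hyperbolic plane with the complete metric $2\cosh^2\gamma\,d\beta^2+\frac12d\gamma^2$ and covariant derivative $D$. Then $|\varphi_{,u}|$ and $|\varphi_{,v}|$ are the magnitudes of the two shears. When $\rho_{,u},\rho_{,v}<0$ the vacuum equations are
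\begin{gather}
\rho=\rho_0+F(v)+G(u),\\
D_u(\sqrt\rho\,\varphi_{,v})=-\frac{\rho_{,v}}{2\sqrt\rho}\,\varphi_{,u},\qquad
D_v(\sqrt\rho\,\varphi_{,u})=-\frac{\rho_{,u}}{2\sqrt\rho}\,\varphi_{,v},\label{wave}\\
(\ln m)_{,A}=\frac{\rho\,|\varphi_{,A}|^2}{|\rho_{,A}|},\qquad A=u,v.\label{mass}
\end{gather}
The two equations in (\ref{wave}) are forms of the same semilinear wave system.

Prescribe smooth data on $\{u=u_0,\ v\ge v_0\}$ and $\{v=v_0,\ u_0\le u<u_1\}$, with $F'<0$, $G'<0$ and $F(\infty)=0$. We assume that $\rho_0+G(u)>0$ for $u<u_1$, so the horizon $v=\infty$ can be followed for as long as its area is positive. The only other assumption is that the total incoming shear is finite:
\begin{equation}\label{finite}
\int_{v_0}^\infty|\varphi_{,v}(u_0,v)|\,dv<\infty.
\end{equation}
By (\ref{mass}), $m$ does not decrease along $u=u_0$, so $e^{\lambda(u_0,v)}\le C|F'(v)|$. The affine parameter
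\[
V=-\int_v^\infty e^{\lambda(u_0,v')}\,dv'
\]
is therefore finite, and the horizon is $V=0$. The function
\[
S(V)=\big(|\rho_{,V}|+|\varphi_{,V}|\big)\big|_{u=u_0}
\]
is determined by the data, and $\int S\,dV<\infty$.

\begin{proposition}\label{exist}
These data have a unique smooth solution on all of $[u_0,u_1)\times[v_0,\infty)$. In the coordinates $(u,V)$ the following hold uniformly on each interval $u_0\le u\le u'<u_1$. The functions $\lambda$, $\ln\rho$ and $\varphi$ extend continuously to $V=0$ and have bounded $u$-derivatives. Moreover
\begin{equation}\label{est}
|\partial_Vg_{ab}|\asymp S(V),\qquad |\partial_V\lambda|+|\partial_u\partial_Vg_{ab}|\le CS(V),\qquad m(u,V)\asymp m(u_0,V),
\end{equation}
where $|\cdot|$ denotes a matrix norm when applied to derivatives of $g_{ab}$.
\end{proposition}

\begin{proof}
We use a light cone estimate of the type familiar from Gowdy spacetimes \cite{mon}. Let $\mathcal A=\sqrt\rho\,|\varphi_{,v}|$ and $\mathcal B=\sqrt\rho\,|\varphi_{,u}|$. For $u\le u'$ the function $\rho$ lies between positive constants, so (\ref{wave}) gives
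\[
|\partial_u\mathcal A|\le C|F'|\,\mathcal B,\qquad |\partial_v\mathcal B|\le C\mathcal A
\]
almost everywhere. On any rectangle with corner $(u_0,v_0)$ where the solution exists, put $I(u)=\int\mathcal A\,dv$. Then $\mathcal B\le C(1+I(u))$ and, since $F'$ is integrable,
\[
I(u)\le I(u_0)+C\int_{u_0}^u(1+I).
\]
By (\ref{finite}) and Gronwall's inequality, $I$ and $\mathcal B$ are bounded independently of the rectangle. Hence $\varphi$ stays in a compact set and
\begin{equation}\label{Acomp}
|\mathcal A(u,v)-\mathcal A(u_0,v)|\le C|F'(v)|.
\end{equation}
These are $C^1$ bounds on every compact rectangle, so the local solution of the characteristic problem continues to the whole region.

By (\ref{wave}), both equations (\ref{mass}) lead to $(\ln m)_{,uv}=\langle\varphi_{,u},\varphi_{,v}\rangle$. They are therefore compatible and determine $m$ and $\lambda$. The right side has bounded integral over rectangles, which gives the last part of (\ref{est}). The statements about $g_{ab}$ follow from (\ref{Acomp}) and (\ref{wave}). In the coordinates $(u,V)$ we have $\lambda(u_0,V)=0$ and
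\[
\lambda_{,uV}=\frac{\rho_{,u}\rho_{,V}}{2\rho^2}-\langle\varphi_{,u},\varphi_{,V}\rangle=O(S).
\]
Integrating in $u$ bounds $\lambda_{,V}$ by $CS$, and integrating in $V$ bounds $\lambda_{,u}$. Continuity at $V=0$ follows because $S$ is integrable.
\end{proof}

The Price law data of \cite{droz} have
\begin{equation}\label{price}
|F'|\asymp v^{-q},\qquad |\varphi_{,v}(u_0,v)|\asymp v^{-q/2},\qquad q>2,
\end{equation}
for large $v$. Then (\ref{mass}) and (\ref{est}) give $\ln m\asymp v$ at every $u<u_1$. This is the exponential mass inflation that was seen numerically. So far, however, we have examined only one coordinate system.

\section{The shear in an arbitrary extension}

In this section there is no symmetry and no field equation. Let $g$ be a smooth metric of the form (\ref{metric}) on
\[
N=\{-d<v<0,\ y\in(-d,d)^3\},\qquad y=(u,\theta^1,\theta^2).
\]
Now $v$ is a regular coordinate, like $V$ above, and the horizon is the coordinate boundary $\mathcal C=\{v=0\}$. We make two assumptions.
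\begin{itemize}
\item[(H1)] The functions $\lambda$, $s^a$, $g_{ab}$, $g^{ab}$ and their first $y$-derivatives are bounded on $N$.
\item[(H2)] We have $\frac12\partial_vg_{ab}=k_{ab}+O(1)$, where $k$ is smooth and symmetric and $|\partial_yk|\le f(v)$ for a measurable function $f$.
\end{itemize}
Up to bounded terms, $k$ is the second fundamental form that combines the outgoing shear and expansion.

Let $\Phi:[0,\infty)\to[0,\infty)$ be convex, vanish only at $0$, and satisfy $\Phi(2t)\le C\Phi(t)$. The examples we need are $t^p$ with $p\ge1$ and $t\ln^b(e+t)$ with $b\ge0$. A \emph{$W^{1,\Phi}$ extension} of a spacetime is a smooth Hausdorff four-manifold $\tilde M$ that contains it as an open submanifold, with a continuous Lorentzian metric $\tilde g$ that extends $g$ and has weak first derivatives with $\Phi(|\partial\tilde g|)$ locally integrable. For $\Phi=t^p$ we write $W^{1,p}$; this says that the connection is locally in $L^p$.

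An \emph{exit curve} is a $C^1$ curve in $\tilde M$ that is timelike up to and including its final point, lies in the original spacetime and is future directed before that point, and ends outside the original spacetime. This is the notion of future extension in \cite{oai}, and corresponds to the future boundary of \cite{sb-lip}. Every proper connected continuous extension has an exit curve or its time reverse \cite{sb-schw}. We say that the extension \emph{crosses $\mathcal C$ at $z_*\in\mathcal C$} if it has an exit curve in $N$ whose coordinates $(v,y)$ tend to $z_*$. The condition at the final point matters. If one asks only for a limit point, a finite piece of a singular horizon can sometimes be hidden by collapsing each generator to a point \cite{cs2}.

\begin{theorem}\label{main}
Assume (H1), (H2) and one of the conditions
\[
\text{\rm(i)}\quad\int_{-d}^0\Phi\big(\sqrt f+|v|f\big)\,dv<\infty,\qquad\qquad
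\text{\rm(ii)}\quad f(v)\le C\big(1+|k(v,y)|\big)\ \text{ on }N.
\]
Suppose that a $W^{1,\Phi}$ extension crosses $\mathcal C$ at $z_*$. Then every neighbourhood of $z_*$ in $\mathcal C$ contains a set $E$ of positive measure such that, for some $v_1<0$,
\[
\int_E\int_{v_1}^0\Phi\big(|k(v,y)|\big)\,dv\,d^3y<\infty.
\]
\end{theorem}

For $\Phi=t^p$ with $p\le2$, condition (i) holds whenever $f\in L^1$ and $vf\in L^2$.

The proof follows the observers who are at rest in a chart of the extension. We show that an open family of them reaches $\mathcal C$, and that those with bounded velocity in the double null frame fill a fixed fraction of small balls. The angular gradient of their velocity is $-k$, up to the connection of the extension. If $k$ were much larger than that connection, the velocity could not be bounded on such a fraction.

We first fix notation. Translate $y$ and shrink $N$ so that $z_*=0$, and let $N_r=\{z\in N:|z|<r\}$, where $z=(v,y)$. By (H1), a future causal vector $X$ in $N$ has $X^u,X^v\ge0$ and $|X^a+s^aX^v|^2\le CX^uX^v$. Along a future causal curve in $N$ we therefore have
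\begin{equation}\label{causal}
|\Delta\theta|\le C\big(\sqrt{\Delta u\,\Delta v}+\Delta v\big),\qquad \text{proper time}\le C\sqrt{\Delta u\,\Delta v}.
\end{equation}
If $X$ is future causal at $(v,y)$ and its components are held fixed, expansion of (\ref{metric}) also gives
\begin{equation}\label{lip}
\big|g_{(v,y')}(X,X)-g_{(v,y)}(X,X)\big|\le C|y'-y|\,X^v(X^u+X^v).
\end{equation}

Let $\tau$ be the exit curve. Choose coordinates $(x^0,\bx)$ of $\tilde M$ on a cube $U=(-L,L)^4$ centred at its endpoint, so that at the origin $\tilde g$ is the Minkowski metric and $\dot\tau$ points along
\[
T=\partial/\partial x^0.
\]
Take $L$ so small that, throughout $U$, causal vectors satisfy $|\mathbf X|\le2|X^0|$, nonzero vectors with $|\mathbf X|\le|X^0|/2$ are timelike, and $-\tilde g(T,T)\asymp1\asymp|\det\tilde g|$. The Euclidean norm $\|X\|$ of the chart then satisfies
\begin{equation}\label{norm}
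\|X\|^2\asymp\tilde g(X,X)+2\,\tilde g(X,T)^2/|\tilde g(T,T)|.
\end{equation}
Put $\Gamma=|\partial_x\tilde g|$. We may assume $\int_U\Phi(\Gamma)\,d^4x<\infty$, and by convexity $\Gamma\in L^1(U)$.

Let $U'=(-L/10,L/10)^4$. A causal curve in $U$ with both ends in $U'$ stays in the compact cube $[-L/2,L/2]^4$. Parametrize $\tau$ by $t=x^0\le0$, and shorten it so that it lies in $U'$ and has $|d\bx/dt|\le1/10$. Let $\mathcal D$ be the component of $N\cap U$ that contains $\tau(t)$ for $t<0$. On $\mathcal D$ the metric and $T$ are smooth, future causal vectors have $X^0>0$, and
\begin{equation}\label{nablaT}
\|\nabla_XT\|\le C\Gamma\|X\|,\qquad d^4x\asymp dv\,d^3y.
\end{equation}
The second relation holds because both sides are comparable to the metric volume form.

\begin{lemma}\label{reach}
For every small $r$ there is a nonempty open set $O\subset\mathcal D$ such that the future integral curve of $T$ from each point of $O$ stays in $N_r\cap U'$ until $v\to0$.
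\end{lemma}

\begin{proof}
We use the following principle twice. Take a continuous family of compact curves with connected parameter space, and an open set. Suppose that every member contained in the open set is contained in a fixed compact subset of it. If one member is contained in the open set, then all are, because this property is both open and closed in the parameter.

\emph{Step 1.} Let $W$ be the component of $N_r\cap U'$ that contains $\tau(t)$ for $t$ near $0$. We claim that, for small $r$,
\begin{equation}\label{liminf}
\liminf_{z\in W,\ z\to0}x^0(z)\ge0.
\end{equation}
Write $\varsigma(t)=(u+v)(\tau(t))$. For $z=(v,y)\in N_r$ define $t_z$ by $v(\tau(t_z))=v$, and put $\xi=y-y(\tau(t_z))$. In the coordinates of $N$ define
\[
\tau_z(t)=\tau(t)+\xi+C_1|\xi|\big(\varsigma(t)-\varsigma(t_z)\big)\,\partial_u,\qquad t_0\le t\le t_z.
\]
Here $C_1$ is large, and $t_0<0$ is then fixed so that $C_1|\varsigma(t_0)|\le1$ and $\tau[t_0,0)\subset N_{d/2}$. The curve $\tau_z$ ends at $z$. The point $\tau_z(t)$ has the same $v$ as $\tau(t)$ and lies within $2|\xi|$ of it. As $z\to0$ we have $t_z\to0$ and $\xi\to0$. For small $r$, therefore, $\tau_z$ lies in $N$ and starts in $U'$.

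With $X=\dot\tau$, the tangent of $\tau_z$ is $X+C_1|\xi|(X^u+X^v)\partial_u$. Since $\partial_u$ is null and $g(X,\partial_u)=-e^\lambda X^v$, (\ref{lip}) bounds its square above by
\[
g_{\tau(t)}(X,X)+(C-2C_1e^\lambda)\,|\xi|\,X^v(X^u+X^v).
\]
This is negative for large $C_1$, so $\tau_z$ is future timelike. If $z$ lies on $\tau$, then $\tau_z$ is part of $\tau$ and lies in $U$. By the principle, $\tau_z\subset U$ for all $z\in W$. Thus $x^0$ increases along $\tau_z$. For each fixed $t\in[t_0,0)$ we get $x^0(z)\ge x^0(\tau_z(t))\to t$ as $z\to0$ in $W$, which proves (\ref{liminf}).

\emph{Step 2.} We claim that there is an $\epsilon>0$ for which the open set
\[
O_\delta=\{z\in W\cap N_{r/2}:\ u<0,\ |v|+|\theta|<\delta,\ x^0<-\epsilon/2\}
\]
is nonempty for every $\delta>0$. Let $o=\tau(-10\epsilon)$ and $-\epsilon<t<0$. Move a point along $\tau$ from $o$ to $\tau(t)$. Then move it along the past null direction $-\partial_u$, for as long as it stays in $N\cap U$ with $x^0\ge-\epsilon$. On this second leg its displacement from $o$ has $\Delta x^0\ge9\epsilon$ and $|\Delta\bx|\le3\epsilon$. On both legs the straight $x$-segment from $o$ to the moving point is therefore timelike, and for small $\epsilon$ these segments lie in a compact subset of $U'$.

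If such a segment lies in $N$, then by (\ref{causal}) it lies in the set
\[
u(o)\le u\le0,\qquad v(o)\le v\le v(\tau(t)),\qquad |\theta-\theta(o)|\le C\big(|u(o)|+|v(o)|\big).
\]
For small $\epsilon$, independently of $t$, this is a compact subset of $N_{r/2}$. The first segment is the point $o$, so by the principle all the segments lie in this set. Since $u$ cannot fall below $u(o)$, the second leg must reach $x^0=-\epsilon$. It does so at a point of $W\cap N_{r/2}$ with $u<0$ and with the same $v$ and $\theta$ as $\tau(t)$. For $t$ near $0$ this point belongs to $O_\delta$.

\emph{Step 3.} Follow $T$ from a point of $O_\delta$ for as long as the curve is in $N\cap U$ with $u\le0$. By (\ref{causal}), $x^0$ grows by at most $C\sqrt\delta$, and $|v|+|\theta|\le C\sqrt\delta$. For small $\delta$ the curve thus stays in $W\cap N_{3r/4}$ with $x^0<-\epsilon/4$. If it reached $u=0$, it would do so at a point with $|z|\le C\sqrt\delta$, contradicting (\ref{liminf}) for small $\delta$. It must therefore leave $N$ while inside $U'$, and the only way to do so is $v\to0$. Take $O=O_\delta$.
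\end{proof}

On $\mathcal D$ write $T_i=g(T,\partial_i)$ for $i=u,1,2$, so that $T_u=-e^\lambda T^v$. We describe $T$ by a boost and an angular velocity,
\[
\alpha=\ln T^v,\qquad w_a=T_a/T^v.
\]
Since
\[
T^a=g^{ab}T_b-s^aT^v,\qquad 2e^\lambda T^uT^v=g^{ab}T_aT_b-g(T,T),
\]
a bound on $|\alpha|+|w|$ bounds all double null components of $T$. From (\ref{norm}) we also have
\begin{equation}\label{frame}
\|\partial_u\|\le C|T_u|,\qquad \|\partial_a\|\le C(1+|T_a|).
\end{equation}
Let $B_v(y,\ell)$ be the Euclidean ball with centre $y$ and radius $\ell$ in the level set of $v$.

\begin{lemma}\label{density}
There are constants $R,c,C_2>0$, $0<\ell_0\le1$ and $v_1<0$, and a set $E\subset\{|y|\le r\}$ of positive measure, with the following property. The set
\[
\mathcal G=\{z\in\mathcal D\cap U':\ |\alpha|+|w|\le R\}
\]
occupies at least a fraction $c$ of $B_v(y,\ell)\subset N$ whenever
\begin{equation}\label{range}
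y\in E,\qquad v_1\le v<0,\qquad C_2|v|\le\ell\le\ell_0.
\end{equation}
\end{lemma}

\begin{proof}
Since $T^v>0$, a small piece of a level set $v=v_1$ in $O$ is parametrized by $\bx$. Label the integral curves of $T$ that start on it by $\bx$, and follow them until $v\to0$. By Fubini's theorem there is a compact set $A$ of labels, of positive measure, on which $\int\Gamma\,dx^0$ is uniformly bounded.

Along these curves
\[
T(T_i)=g(\nabla_TT,\partial_i)+\tfrac12(\partial_ig_{\mu\nu})T^\mu T^\nu.
\]
By (\ref{lip}), the last term is at most $CT^v\,T(u+v)$ in absolute value. Using (\ref{nablaT}) and (\ref{frame}) we obtain
\[
\big|T(\ln|T_u|)\big|\le C\Gamma+C\,T(u+v),\qquad
|T(T_a)|\le C\Gamma(1+|T_a|)+CT^v\,T(u+v).
\]
The function $u+v$ is bounded, and the initial values are bounded because $A$ is compact. The first inequality therefore bounds $|\alpha|$. The second, with Gronwall's inequality, then bounds $T_a$. So all these curves lie in $\mathcal G$ for some $R$.

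Let $P_v(\bx)$ be the value of $y$ at which the curve $\bx$ meets the level $v$. The map $P_v$ is smooth and injective. The change of variables from $(x^0,\bx)$ to $(v,\bx)$ has Jacobian $T^v$, so by (\ref{nablaT})
\[
T^v\,|\det DP_v|=\Big|\det\frac{\partial(v,y)}{\partial(x^0,\bx)}\Big|\asymp1.
\]
Hence $|P_v(A')|\asymp|A'|$ for measurable $A'\subset A$, uniformly in $v$. Since $dy/dv$ is bounded along the curves, $P_v$ converges on $A$ to a continuous map $P_0$, and $|P_v-P_0|\le C_2|v|/2$ for some $C_2$.

Define a nonzero measure on $\{|y|\le r\}$ by $\mu(Z)=|P_0^{-1}(Z)|$. If $\ell\ge C_2|v|$, every curve that ends in $B_0(y,\ell/2)$ passes through $\mathcal G\cap B_v(y,\ell)$. Therefore
\begin{equation}\label{mu}
\mu\big(B_0(y,\ell/2)\big)\le C\,|\mathcal G\cap B_v(y,\ell)|\le C\ell^3.
\end{equation}
As $v$ may be taken arbitrarily close to $0$, the outer inequality holds for all balls, and $\mu$ is absolutely continuous. By the Lebesgue differentiation theorem there are a set $E$ of positive measure and constants $c',\ell_0>0$ such that $\mu(B_0(y,\ell/2))\ge c'\ell^3$ for $y\in E$ and $\ell\le\ell_0$. Decrease $\ell_0$ so that $\ell_0\le1$ and $r+\ell_0<d$. The first inequality in (\ref{mu}) now proves the lemma.
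\end{proof}

Let $H=\Gamma$ on $\mathcal D$ and $H=0$ on the rest of $N$. By (\ref{nablaT}),
\begin{equation}\label{H}
\int_N\Phi(H)\,dv\,d^3y<\infty.
\end{equation}
We write $\langle\,\cdot\,\rangle$ for the average over $B_v(y,\ell)$.

\begin{lemma}\label{shear}
For all $(v,y,\ell)$ in the range (\ref{range}),
\begin{equation}\label{key}
|k(v,y)|\le C\big(\ell^{-1}+\ell f(v)+\langle H\rangle\big).
\end{equation}
\end{lemma}

\begin{proof}
On $\mathcal D$ we have
\[
\partial_aT_i=g(\nabla_aT,\partial_i)+\tfrac12T^\mu\big(\partial_ag_{\mu i}+\partial_ig_{\mu a}-\partial_\mu g_{ai}\big).
\]
The only $v$-derivative here is $\partial_vg_{ai}$, and it vanishes for $i=u$ because $g_{au}=0$. On any set where $|\alpha|+|w|\le R'$, the hypotheses (H1), (H2) and the bounds (\ref{nablaT}), (\ref{frame}) therefore give
\begin{equation}\label{grad}
\partial_a\alpha=O(1+H),\qquad \partial_aw_b=-k_{ab}+O(1+H),
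\end{equation}
with constants that depend on $R'$.

Fix a ball $B_v(y,\ell)$. Rotate $(\theta^1,\theta^2)$ by a constant orthogonal matrix so that $k(v,y)$ is diagonal and $\kappa=k_{11}(v,y)$ is the eigenvalue of largest modulus. Our constants are uniform under such rotations. Throughout the ball $k_{11}=\kappa+O(\ell f)$ and $k_{12}=O(\ell f)$.

Choose three smooth functions, independently of the ball. The first, $\psi_0$, has compact support in $U$, takes values in $[0,1]$ and equals $1$ on $U'$. The second, $\psi$, has compact support in $\mathbb R$, takes values in $[0,1]$ and equals $1$ on $[-R,R]$. The third, $h$, has compact support in $\mathbb R$ and satisfies
\[
h'=1\ \text{ on }[-R,R],\qquad h'\ge-c/2\ \text{ everywhere}.
\]
Such an $h$ exists, since it may return to zero as slowly as we please. On $\mathcal D$ set
\[
\Psi=\psi_0\,\psi(\alpha)\,\psi(w_2),\qquad Q=\Psi\,h(w_1),\qquad J=\Psi\,h'(w_1),
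\]
and let $Q=J=0$ elsewhere in $N$. A boundary point of $\mathcal D$ in $N$ lies outside $U$, so $Q$ vanishes near it. Thus $Q$ is smooth and bounded on $N$.

Wherever $Q$ or $J$ is nonzero, $|\alpha|+|w|$ is bounded by a fixed $R'$. There (\ref{grad}) applies, and $\partial_1\psi_0=O(1)$ by (\ref{frame}). On the whole ball we get
\[
\partial_1Q=-\kappa J+O(1+\ell f+H).
\]
The divergence theorem gives $|\langle\partial_1Q\rangle|\le C/\ell$. On the other hand $J=1$ on $\mathcal G$ and $J\ge-c/2$ everywhere, so Lemma \ref{density} gives $\langle J\rangle\ge c/2$. Averaging the last equation proves (\ref{key}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In case (i), move $v_1$ towards $0$ so that $C_2|v_1|\le\ell_0$, and take
\[
\ell(v)=\max\big\{C_2|v|,\ \min(\ell_0,f(v)^{-1/2})\big\}.
\]
Then (\ref{key}) gives $|k|\le C(1+\sqrt f+|v|f+\langle H\rangle)$ for $y\in E$. In case (ii), take $\ell$ to be a constant so small that the term $C\ell f$ in (\ref{key}) is at most $(1+|k|)/2$, and move $v_1$ so that $C_2|v_1|\le\ell$. Then $|k|\le C(1+\langle H\rangle)$ for $y\in E$.

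In both cases $\ell$ does not depend on $y$. Jensen's inequality and Fubini's theorem give, for each $v$,
\[
\int_E\Phi(\langle H\rangle)\,d^3y\le\int\Phi(H(v,y))\,d^3y.
\]
The theorem follows from (\ref{H}) and the doubling property of $\Phi$, since $r$ was arbitrarily small.
\end{proof}

\section{The strength of the singularity}

We return first to plane waves. Although the extension need not have any symmetry, it can never improve on the coordinates $(u,V)$.

\begin{theorem}\label{plane}
For the spacetimes of Proposition \ref{exist} the following are equivalent.
\begin{itemize}
\item[(a)] Some $W^{1,\Phi}$ extension crosses the horizon $\{V=0,\ u_0<u<u_1\}$ at some point.
\item[(b)] The integral $\int\Phi(S)\,dV$ is finite.
\item[(c)] Some $W^{1,\Phi}$ extension crosses this horizon at every point.
\end{itemize}
For $\Phi=t^2$ these statements hold if and only if $m(u_0,v)$ is bounded. For the Price data (\ref{price}) they fail for $\Phi=t^p$ with any $p>1$, and they hold for $\Phi=t\ln^b(e+t)$ if and only if $b<q/2-1$.
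\end{theorem}

\begin{proof}
By Proposition \ref{exist}, (H1), (H2) and (ii) hold near each point of the horizon, with $k=\frac12\partial_Vg_{ab}$ and $f=CS$. Since $|k|\asymp S$, Theorem \ref{main} shows that (a) implies (b). Given (b), extend $\lambda$ and $g_{ab}$ as even functions of $V$. The resulting metric is continuous, and its weak derivatives are locally bounded by $C(1+S(-|V|))$. The integral curves of $\partial_u+\partial_V$ give exit curves, so (c) holds. Clearly (c) implies (a).

On $u=u_0$ we have $m\asymp|\rho_{,V}|$, and (\ref{mass}) becomes the Raychaudhuri equation
\[
(\sqrt\rho)_{,VV}=-\tfrac12\sqrt\rho\,|\varphi_{,V}|^2.
\]
So $m$ is bounded if and only if $\varphi_{,V}\in L^2(dV)$. In that case $\rho_{,V}$ is bounded too, so this is equivalent to $S\in L^2(dV)$.

For Price data, $dV/dv\asymp|F'|/m$ gives $S\asymp v^{q/2}m$. Hence $\ln S\asymp v$ and $S\,dV\asymp v^{-q/2}dv$ for large $v$. It follows that $\int S^p\,dV$ diverges for $p>1$, and that $\int S\ln^b(e+S)\,dV$ converges exactly when $\int^\infty v^{b-q/2}\,dv$ does.
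\end{proof}

The same reasoning applies to a spherical metric with area radius $r(u,v)$ and horizon $v=0$. Suppose that $\lambda$, $\ln r$ and their $u$-derivatives are bounded, and that $|r_{,uv}|\le C(1+|r_{,v}|)$. For a charged hole with a neutral massless scalar field or radial null dust, the last bound follows from the others by Einstein's equations. By Gronwall's inequality the values of $1+|r_{,v}|$ at different $u$ are comparable, so (ii) holds. If $r_{,v}\notin L^p(dv)$, then no $W^{1,p}$ extension crosses the horizon. Under these bounds on the $u$-derivatives, the symmetry assumption on the extension in \cite{cs2} can thus be dropped.

We now turn to Luk's vacuum spacetimes, which have no symmetry \cite[Theorem 2]{luk}. They are foliated by spheres of constant $(u,v)$, with $0\le u<u_*$, $0\le v<v_*$ and $e^\lambda=2\Omega^2$. The null normals $e_3,e_4$ are normalized by $e_3u=e_4v=\Omega^{-1}$. We use the standard notation of \cite{luk}: $\chi,\chib$ are the outgoing and ingoing second fundamental forms, $\eta,\etab,\omega,\omb$ are the remaining Ricci coefficients, and $K$ is the Gauss curvature. We write $\nabla_{\!S}$ for the connection of the spheres.

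We need the following bounds. They come from Luk's a priori estimates and the proof of his Theorem 3, together with Sobolev embedding on the spheres.
\begin{itemize}
\item[(L1)] The quantities $\ln\Omega$, $\eta$, $\etab$, $\nabla_{\!S}\eta$, $\nabla_{\!S}\etab$, $K$ and the areas of the spheres are bounded.
\item[(L2)] We have $|\chi|+|\nabla_{\!S}\chi|+|\omega|\le f(v)$, where $\int f_1^2f^2\,dv<\infty$ for a positive decreasing weight $f_1$ with $\int f_1^{-2}\,dv<\infty$. Likewise $|\chib|+|\nabla_{\!S}\chib|+|\omb|\le\underline f(u)$, with a weight $f_2(u)$.
\item[(L3)] The functions $f$ and $\underline f$ are bounded on compact subintervals of $[0,v_*)$ and $[0,u_*)$ respectively.
\end{itemize}
The Cauchy--Schwarz inequality gives $f,\underline f\in L^1$. Monotonicity of $f_1$ gives $v_*-v\le Cf_1(v)^2$, and so $(v_*-v)f\in L^2$.

\begin{theorem}\label{lukthm}
Let $1<p\le2$, and consider a vacuum spacetime satisfying (L1)--(L3), in particular one of Luk's spacetimes. Suppose that
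\begin{equation}\label{blow}
\int_0^{v_*}|\chi|^p\,dv=\infty\quad\text{along almost every generator of }\{u=0\}.
\end{equation}
Then no $W^{1,p}$ extension has an exit curve along which $v\to v_*$ and $\lim u<u_*$. If also $\int_0^{u_*}|\chib|^p\,du=\infty$ along almost every generator of $\{v=0\}$, then no $W^{1,p}$ extension has any exit curve.
\end{theorem}

For $p=2$ the hypotheses follow from those of \cite[Theorem 4]{luk}, which impose the same divergence on the shears. The answer to the question in \cite[Remark 6]{luk} is therefore that no continuous future extension has a square integrable connection. If the two shears have the profile $x^{-1}\ln^{-\sigma}(1/x)$ with $\sigma>1$ along almost every generator, where $x=v_*-v$ or $u_*-u$, then every $p>1$ is excluded.

\begin{proof}
Work first in a region $u\le u'<u_*$. Take $\theta^a$ constant along the generators of $\{u=0\}$, and then constant along $e_3$. The metric has the form (\ref{metric}), with $\partial_u=\Omega e_3$ and with $s=0$ on $\{u=0\}$. In these coordinates
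\begin{gather*}
\partial_ug_{ab}=2\Omega\chib_{ab},\qquad
\partial_vg_{ab}=2\Omega\chi_{ab}+(\mathcal L_sg)_{ab},\\
\partial_us^a=2\Omega^2(\etab-\eta)^a,\qquad
\partial_u\lambda=-4\Omega\omb,\qquad
\partial_a\lambda=(\eta+\etab)_a.
\end{gather*}
Integrate the second equation along $u=0$, using $f\in L^1$, and then the first equation in $u$. This bounds $g_{ab}$ and $g^{ab}$. Along the same paths the Christoffel symbols of $g_{ab}$ change at rates $O(|\nabla_{\!S}(\Omega\chi)|)$ and $O(|\nabla_{\!S}(\Omega\chib)|)$, so they are bounded as well. The last three equations then bound $s$, $\partial_ys$ and $\partial_y\lambda$. This proves (H1), and $\frac12\partial_vg_{ab}=k_{ab}+O(1)$ with $k=\Omega\chi$.

In vacuum, the null structure equations express the $e_3$-derivative of $\chi$ as a sum of terms of the types $\chib\chi$, $\omb\chi$, $\nabla_{\!S}\eta$, $\eta\eta$ and $K$. Hence
\begin{equation}\label{trans}
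|\partial_uk|\le C(1+|k|).
\end{equation}
Together with (L2) this gives $|\partial_yk|\le C(1+f)$. So (H2) and (i) hold for $\Phi=t^p$, with $v-v_*$ as the regular coordinate.

Suppose an exit curve has $v\to v_*$ and $\lim u<u'$. Its limiting $u$ is positive, and its angular position converges by (\ref{causal}). Theorem \ref{main} then gives $k\in L^p(dv)$ for a set of $(u,\theta)$ of positive measure. By (\ref{trans}), $1+|k(u,v,\theta)|\asymp1+|k(0,v,\theta)|$. This contradicts (\ref{blow}) and proves the first statement.

For the second statement, apply the first also with $u$ and $v$ exchanged. An exit curve cannot remain in a compact part of the spacetime, so every exit curve has $(u,v)\to(u_*,v_*)$. We exclude this corner by a volume count; an analogous step for geodesics occurs in \cite{oai}.

Suppose that $\tau$ is an exit curve, and choose $U$, $T$ and $\Gamma$ at its endpoint as in Section 3. The proper time available to the future of any point is at most $C\sqrt{(u_*-u)(v_*-v)}$. For $t$ near $0$, the integral curves of $T$ that start near $\tau(t)$ therefore leave the spacetime inside $U$. Each of them, up to its first exit, is an exit curve, and so tends to the corner.

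Write $T=T^3e_3+T^4e_4+T^ae_a$ with $e_a$ orthonormal on the spheres. Then $T^3=\Omega\,T(u)$, $T^4=\Omega\,T(v)$ and $|T^a|^2\le4T^3T^4$. Differentiate $T^3=-\frac12g(T,e_4)$ along $T$, using $\|e_4\|\le CT^3$ and
\[
\nabla_{e_a}e_4=\chi_{ab}e_b-\tfrac12(\eta-\etab)_ae_4,\qquad
\nabla_{e_3}e_4=2\eta_ae_a+2\omb e_4,\qquad
\nabla_{e_4}e_4=-2\omega e_4.
\]
The result is
\[
|T(\ln T^3)|\le C\big(\Gamma+(1+f)\,T(v)+(1+\underline f)\,T(u)\big),
\]
and the same bound holds for $T^4$. The right side is integrable along almost every curve. There is thus a positive measure set of labels $\bx$ whose curves have $T(u),T(v)\le R$ for a common $R$, and have $x^0$-length bounded below. For small $\delta$, the final portions of these curves of $x^0$-length $\delta$ fill a volume of at least $c\delta$, with $c>0$ fixed. But they lie in the region $u_*-u\le R\delta$, $v_*-v\le R\delta$, whose volume is $O(\delta^2)$. This is a contradiction.
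\end{proof}

\section{Conclusion}

In the plane wave model, a null boundary forms for all data of finite total shear, and the best regularity of any continuation through it can be read off from the initial data. Divergence of the mass function, the effect computed in \cite{droz}, is equivalent to the absence of a continuation with square integrable connection. For a Price tail even the exponent $q$ is an invariant of the singularity, since it fixes the threshold $b=q/2-1$.

The obstruction does not rely on symmetry, and it settles the square integrable extension problem for Luk's vacuum singularities. We do not claim a new theorem for asymptotically flat perturbations of Kerr. To apply Theorem \ref{main} to the interiors of \cite{gur,ls}, one must check its upper bounds there and turn the known lower bounds on curvature into divergence of the shear along almost every generator. That step is not carried out here.

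\end{document}
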